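\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemm}{Lemma}
\newtheorem{cor}{Corollary}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\FF}{{\mathbb F}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\simq}{\sim_{\QQ}}
\newcommand{\Nklt}{\operatorname{Nklt}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\NE}{\operatorname{NE}}

\begin{document}
\title[Fibres of Fano--Mori contractions]
{The second Betti number of a fibre of a Fano--Mori contraction}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract.} Consider a projective morphism from a smooth
complex variety $X$ for which $-K_X$ is relatively ample. We show that
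the second Betti number of a connected fibre is bounded in terms of the
dimension of that fibre alone, whatever the dimension of $X$. The same
holds when $X$ has Gorenstein canonical singularities. As an
application, we bound the Picard number of the Fano manifolds, of any
dimension, which contract onto a projective space with fibres of given
dimension. The main tool is a Lefschetz theorem for minimal log
canonical centres.

\section*{Introduction}

Mori theory studies Fano manifolds through the fibres of their
contractions. A typical example is Bonavero's classification of the
toric varieties whose blow-up at a point is Fano \cite{Bon02}, extended
to all manifolds in \cite{BCW02}. The decisive step in \cite{Bon02} is
local: two blow-ups with one-dimensional fibres cannot be piled up over
the same point, since this would create a curve of anticanonical degree
zero. The dimension of the variety plays no role. We prove here that a
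finiteness statement of this kind holds for all contractions.

\begin{theo}\label{main}
For every integer $d\geq 0$ there is a constant $c(d)$ with the
following property. Let $f:X\to T$ be a projective morphism of complex
varieties, where $X$ is smooth, or has Gorenstein canonical
singularities, and $-K_X$ is $f$-ample. If $F$ is a connected component
of a fibre of $f$ and $\dim F\leq d$, then
$$b_2(F)\leq c(d).$$
More generally, this holds whenever there are a klt pair $(X,\Delta)$
and an $f$-ample Cartier divisor $L$ such that $-(K_X+\Delta+L)$ is
$f$-nef.
\end{theo}

The morphism may be of fibre type, divisorial or small, the fibre may be
reducible, and nothing is assumed on $\dim X$ or on the coefficients of
$\Delta$.

When $X$ is smooth, a general fibre is a Fano manifold, and its Betti
numbers are bounded by the theorem of Koll\'ar, Miyaoka and Mori
\cite{KMM92}. Special fibres have been described in dimension one and,
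in many cases, in dimension two \cite{And85}, \cite{AW98}. There are
general boundedness theorems for Fano fibrations, due to Birkar
\cite{Bir24} and to Han, Qi and Zhuang \cite{HQZ25}, but they fix the
dimension of $X$ and need a further bound on a degree or on a local
volume. For estimates which do not involve $\dim X$, the model is
Casagrande's inequality $\rho(X)-\rho(D)\leq 8$ for a prime divisor $D$
in a Fano manifold \cite{Cas12}.

Ampleness cannot be weakened to nefness in Theorem \ref{main}, as the
minimal resolution of an $A_k$ singularity shows. The Cartier condition
cannot be dropped either: there are toric surfaces, birational over
$\CC^2$, with relatively ample anticanonical class and arbitrarily many
exceptional curves. Note also that the fibres in the last assertion do
not form a bounded family. Every Hirzebruch surface $\FF_k$ with
$k\geq 2$ occurs, with $\Delta=(1-\frac1k)\sigma_-+\frac1k\sigma_+$,
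where $\sigma_\pm$ are sections of self-intersection $\pm k$.

Here are two consequences. The first applies to any sequence of blow-ups
producing a Fano manifold. The Fano blow-ups of \cite[Theorem 1]{Bon02}
fall under the case $d=1$ of the second.

\begin{cor}\label{blow}
Let $f:X\to T$ be a projective birational morphism onto a normal
variety, with $X$ smooth and $-K_X$ $f$-ample. Then a fibre of dimension
at most $d$ meets at most $c(d)$ exceptional prime divisors.
\end{cor}

\begin{cor}\label{fano}
Let $X$ be a Fano manifold with a surjective morphism onto a projective
space, or onto a smooth complete intersection, whose fibres are
connected and of dimension at most $d$. Then $\rho(X)$ is bounded in
terms of $d$ only.
\end{cor}

Theorem \ref{main} follows by induction from a result of Lefschetz type.
The constant $\beta(d)$ in it, defined in Section 1, is the largest
Picard number in a certain bounded family of varieties of dimension at
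most $d$.

\begin{theo}\label{lef}
Let $f:X\to T$ be a projective morphism with $T$ affine and
$f_*\OO_X=\OO_T$, let $F=f^{-1}(t)$ be a fibre of dimension at most $d$,
and let $L$ be an ample Cartier divisor on $X$. Let $(X,\Delta)$ be a
klt pair and $(X,B)$ a log canonical pair such that
$$K_X+\Delta+L\simq 0\simq K_X+B+L.$$
Suppose that $(X,B)$ is not klt and that all its log canonical centres
lie in $F$. Then one of these centres, $W$, is contained in all the
others, and
$$b_2(F)\leq \rho(W)+d+\beta(d).$$
\end{theo}

The idea of bounding a Picard number by descending to log canonical
centres was used by K.~Fujita for log Fano manifolds with reduced simple
normal crossing boundary \cite[Section 3]{Fuj14}. In our situation the
centres are singular and may have arbitrarily large codimension. We
consider the polyhedral cone of divisors which are free along $W$. From
a flag of faces of this cone we build a chain of centres inside $F$, and
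we show that the chain is strictly increasing at all but $\beta(d)$
steps.

We obtain $c(d)=(d+1)(d+\beta(d))$. This is not explicit, because
$\beta(d)$ comes from the theorems of Birkar \cite{Bir19} and
Hacon--Xu \cite{HX15}, applied in dimension at most $d$. We do not know
whether $\rho(X)-\rho(T)$ is bounded in terms of $d$ when the target $T$
in Corollary \ref{fano} is arbitrary.

\section{Notation}

We work over $\CC$ and follow \cite{KM98}. A pair $(X,B)$ consists of a
normal variety and an effective $\QQ$-divisor such that $K_X+B$ is
$\QQ$-Cartier. We write lc for log canonical, \emph{centre} for lc
centre, and $\Nklt(X,B)$ for the non-klt locus. A \emph{stratum} of an
lc pair $(X,B)$ is a centre or $X$ itself. A divisor is
\emph{$\QQ$-effective} if it is $\QQ$-linearly equivalent to an
effective one. All coefficients are rational. Besides Nadel's vanishing
theorem, we use the following facts.

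\smallskip

\noindent(A) \emph{Varieties of Fano type} \cite[Corollaries 1.1.9 and
1.3.2]{BCHM}. Let $X$ be projective over an affine variety $T$, with
$(X,\Delta)$ klt and $-(K_X+\Delta)$ ample. The section ring of any
finitely generated group of Cartier divisors on $X$ is finitely
generated. On a small $\QQ$-factorialization of $X$ one can run a
minimal model program (MMP) over $T$ for any $\QQ$-effective divisor,
and it ends with a model on which this divisor is semiample.

\smallskip

\noindent(B) \emph{Centres.} The intersection of two centres of an lc
pair $(X,B)$ is a union of centres \cite[Theorem 9.1]{Fuj11}. Let
$\pi:(X'',B'')\to(X,B)$ be a dlt modification and $Z$ a stratum of
$(X'',B'')$. Then each centre of $(X,B)$ contained in $\pi(Z)$ is the
image of a stratum contained in $Z$ \cite[Corollary 4.42]{Kol13}.

\smallskip

\noindent(C) \emph{Perturbation.} Let $(X,B)$ be lc and let $\Theta$ be
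a $\QQ$-Cartier divisor such that $B+\varepsilon\Theta\geq0$ for small
$\varepsilon>0$. Take a log resolution of $X$, $B$ and $\Theta$, and let
$\cE$ be the finite set of its prime divisors with log discrepancy $0$
for $(X,B)$. We always choose the resolution so that every centre is the
image of some $E\in\cE$. For small $\varepsilon>0$, the locus
$\Nklt(X,B+\varepsilon\Theta)$ is the union of the images of those
$E\in\cE$ with $\ord_E\Theta\geq0$. If $\ord_E\Theta\leq0$ for all
$E\in\cE$, then $(X,B+\varepsilon\Theta)$ is lc, and its centres are
centres of $(X,B)$ which do not depend on $\varepsilon$. All this is
read off the resolution.

\smallskip

\noindent(D) \emph{Subadjunction} \cite[Theorem 4.1]{FG12}. Let $W$ be a
projective minimal centre of a quasi-projective lc pair $(X,B)$. There
is a klt pair $(W,\Delta_W)$ with $K_W+\Delta_W\simq(K_X+B)|_W$. (The
theorem is stated for projective $X$. Its proof takes place on a stratum
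of a dlt modification lying over $W$, and only needs $W$ to be
projective.)

\smallskip

\noindent(E) \emph{Curves meeting the non-klt locus}
\cite[Theorem 1.7]{FH23}. Let $(Z,B)$ be any pair and $h$ a projective
morphism from $Z$ such that $-(K_Z+B)$ is $h$-ample and $h$ is finite on
$\Nklt(Z,B)$. If some curve contracted by $h$ meets $\Nklt(Z,B)$, then
there is such a curve $C$ with $-(K_Z+B)\cdot C\leq1$.

\smallskip

\noindent(F) \emph{The constants.} Fix $d$, and let $Z$ denote a
projective variety of dimension at most $d$.
\begin{itemize}
\item By \cite[Theorem 1.1]{Kol93}, there is an integer $m=m(d)\geq2$
such that $|mL|$ is base point free whenever $(Z,\Delta)$ is klt and $L$
is an ample Cartier divisor with $K_Z+\Delta+L\simq0$.
\item By \cite[Theorem 1.7]{Bir19}, there is a multiple $r=r(d)$ of $m$
with the following property. If $Z$ is of Fano type, $(Z,\Gamma)$ is lc,
$m\Gamma$ is integral and $-(K_Z+\Gamma)$ is nef, then there is
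$B\geq0$ such that $(Z,\Gamma+B)$ is lc and $r(K_Z+\Gamma+B)\sim0$.
\item By \cite[Theorem 1.3]{HX15}, the klt pairs $(Z,\Gamma)$ with
$r\Gamma$ integral, $\Gamma$ big and $K_Z+\Gamma\simq0$ form a bounded
family. We let $\beta(d)$ be the largest Picard number of such a $Z$.
\end{itemize}

\section{A Lefschetz theorem for the minimal centre}

This section is devoted to Theorem \ref{lef}, whose notation and
hypotheses are kept throughout. Unless another pair is named, centres
and strata are those of $(X,B)$.

\subsection{Divisors which are free along the minimal centre}

We begin with the usual tie-breaking argument.

\begin{lemm}\label{tie}
Let $(X,B')$ be lc and let $Z$ be a union of some of its minimal
centres. There are pairs $(X,B'')$ with $\Nklt(X,B'')=Z$ and
$$K_X+B''+L\simq(1-\eta)(K_X+B'+L)+\eta'L,$$
where $\eta,\eta'>0$ are arbitrarily small.
\end{lemm}

\begin{proof}
Choose $H\in|sL|$, for $s$ large, which contains $Z$ and no other centre
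of $(X,B')$. If $E$ has log discrepancy $0$ for $(X,B')$, then
$\ord_E(\Delta-B')<0$ because $(X,\Delta)$ is klt. Now apply (C) to
$(X,B')$ and $\Theta=H+\delta(\Delta-B')$, with $\delta>0$ small.
\end{proof}

Suppose that $(X,B)$ has two minimal centres. They are disjoint by (B).
By Lemma \ref{tie}, their union is the non-klt locus of a pair
$(X,B'')$ with $-(K_X+B'')$ ample. Nadel vanishing gives a regular
function on $X$ equal to $0$ on one and to $1$ on the other. This is
absurd, since regular functions are constant on $F$. So there is a
single minimal centre $W$, and every stratum contains it.

Next we represent $H^2(F,\QQ)$ by divisors. Since $R^if_*\OO_X=0$ for
$i>0$, the exponential sequence identifies $H^2(F,\ZZ)$ with the Picard
group of the analytic germ of $X$ along $F$. By Artin approximation
\cite[Theorem 3.5]{Art69}, we may replace $T$ by an affine \'etale
neighbourhood of $t$ and assume that Cartier divisors on $X$ span
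$H^2(F,\QQ)$. Choose a $\QQ$-vector space of $\QQ$-Cartier divisors
which maps isomorphically onto $H^2(F,\QQ)$. Let $V$ be the subspace of
those which are numerically trivial on $W$, and put $k=\dim V$. Then
$b_2(F)\leq\rho(W)+k$, and we have to prove that
\begin{equation}\label{goal}
k\leq d+\beta(d).
\end{equation}

Let $\Lambda$ be the formal direct sum $\QQ L\oplus V$. Its elements are
viewed as $\QQ$-Cartier divisors. We call one \emph{$W$-free} if its
stable base locus does not meet $W$.

By (A), the section ring of a lattice of Cartier divisors in $\Lambda$
has finitely many homogeneous generators. A point $x$ is outside the
stable base locus of $M\in\Lambda$ exactly when $M$ lies in the cone
spanned by the degrees of the generators which do not vanish at $x$.
Only finitely many such cones occur. Hence the $W$-free elements are the
rational points of a rational polyhedral cone $\cC\subset\Lambda_\RR$.
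The ample divisor $L$ lies in its interior. We set
$$\Pi=\cC\cap(L+V_\RR).$$

This is a rational polyhedron of dimension $k$, and it contains no line.
Indeed, otherwise $D$ and $-D$ would both be $W$-free for some nonzero
$D\in V$. Take sections of $sD$ and of $-sD$ which do not vanish at a
point of $W$. Their product is a function on $T$ which is nonzero at
$t$. So $sD$ is trivial along $F$, contrary to the choice of $V$.

For each facet $\Sigma$ of $\Pi$, let $\ell_\Sigma$ be the linear form
on $\Lambda$ which vanishes on $\Sigma$ and has value $1$ at $L$. It is
nonnegative on $\cC$. It defines the only facet of $\cC$ which meets the
relative interior of $\Sigma$.

\begin{lemm}\label{facet}
Let $(X,B')$ be an lc pair having $W$ as a minimal centre, and suppose
that $K_X+B'+L\simq Q$ with $Q\in\Lambda$. Then $\ell_\Sigma(Q)\geq0$
for every facet $\Sigma$ of $\Pi$.
\end{lemm}

\begin{proof}
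Suppose that $\ell_\Sigma(Q)<0$. Lemma \ref{tie} gives a pair $(X,B'')$
with non-klt locus $W$ and $K_X+B''+L\simq Q''$, where $Q''\in\Lambda$
and $\ell_\Sigma(Q'')<0$. Let $W^\sharp$ be the projective scheme,
supported on $W$, defined by the multiplier ideal of $(X,B'')$.

Let $R$ be a rational point in the relative interior of $\Sigma$. For
$s$ large and divisible, $sR-Q''$ is in the interior of $\cC$. Hence
$$(sR-L)-(K_X+B'')\simq\theta L+G,$$
with $\theta>0$ and $G$ a $W$-free divisor. We take for $G$ a general
member of a large multiple of its class, divided by that multiple. Then
$(X,B''+G)$ and $(X,B'')$ have the same multiplier ideal near $W$. Since
$sR-L$ is Cartier, Nadel vanishing shows that the restriction
$$H^0(X,sR-L)\longrightarrow H^0(W^\sharp,sR-L)$$
is surjective.

Now $R|_W\equiv L|_W$ is ample and $W^\sharp$ does not depend on $s$. So
$sR-L$ is globally generated on $W^\sharp$ for $s$ large, and is
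therefore $W$-free. This contradicts $\ell_\Sigma(sR-L)=-1$.
\end{proof}

\subsection{Lines through the minimal centre}

For a rational point $M$ of $\Pi$, consider the map
$$\psi_M:X\dashrightarrow T_M=\Proj\bigoplus_s H^0(X,sM).$$
It is a morphism near $W$, hence at the generic point of every stratum.
It is finite on $W$, because $M|_W$ is ample.

\medskip

\noindent{\bf Definition.} A stratum $Y$ is \emph{$M$-contracted} if
$\psi_M(Y)=\psi_M(W)$. Equivalently, every section of a multiple of $M$
which vanishes on $W$ vanishes on $Y$.

\medskip

An $M$-contracted stratum lies in $F$, and the strata which it contains
are also $M$-contracted. The definition only involves the moving part of
$M$. The next proposition shows that, for the smallest strata, it has a
numerical consequence for $M$ itself.

\begin{prop}\label{lines}
Let $Y$ be minimal among the strata different from $W$, and suppose that
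$Y$ is $M$-contracted. For $y\in Y$ general, let $Y_y$ be the closure of
the component through $y$ of the fibre of $\psi_M|_Y$. Then $Y_y$ has
positive dimension and meets $W$, and $M$ is numerically trivial on
$Y_y$.
\end{prop}

\begin{proof}
\emph{Step 1: a model on which $M$ is semiample.} By (A), the ample
model $\varphi:X\dashrightarrow X'$ of $M+\varepsilon L$ does not depend
on $\varepsilon$, for small $\varepsilon>0$. The map $\varphi$ is a
birational contraction. It is an open immersion outside the stable base
locus of $M$, and we identify $W$ with its image. The divisors
$M'=\varphi_*M$ and $L'=\varphi_*L$ are $\QQ$-Cartier. The first is
semiample and defines $g:X'\to T_M$, and the second is $g$-ample.

Let $p$ and $q$ be the projections from the normalized graph of
$\varphi$ to $X$ and $X'$. For small $\varepsilon\geq0$, the asymptotic
fixed part of $p^*(M+\varepsilon L)$ is the effective divisor
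$$E_\varepsilon=p^*(M+\varepsilon L)-q^*(M'+\varepsilon L')
=E_0-\varepsilon G,\qquad G=q^*L'-p^*L.$$
If $M+aL$ is ample, with $a>0$, subadditivity of fixed parts gives
$E_\varepsilon\leq(1-\varepsilon/a)E_0$. Hence
$E_0/a\leq G\leq E_0/\varepsilon$ for small $\varepsilon>0$. So $G$ and
$E_0$ are effective with the same support, and this support does not
meet $p^{-1}(W)$.

Let $C'\subset X'$ be a curve contracted by $g$ and meeting $W$. Let $C$
and $\widehat C$ be its strict transforms in $X$ and in the graph. Then
\begin{equation}\label{deg}
L'\cdot C'=L\cdot C+G\cdot\widehat C\geq L\cdot C\geq1.
\end{equation}
If $L'\cdot C'=1$, then $L\cdot C=1$ and $\widehat C$ is disjoint from
$G$. In that case $M\cdot C=M'\cdot C'+E_0\cdot\widehat C=0$.

\smallskip

\emph{Step 2: adjunction.} Put $B'=\varphi_*B$. Since $K_X+B+L\simq0$,
we have $K_{X'}+B'\simq-L'$ and
$$p^*(K_X+B)=q^*(K_{X'}+B')+G.$$
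Thus $(X',B')$ is lc and its strata are the birational transforms of
those of $(X,B)$. Let $Y'$ be the transform of $Y$. Then $g(Y')=g(W)$,
and $W$ is the only stratum strictly contained in $Y'$.

Let $\pi$ be a dlt modification of $(X',B')$. Let $Z_1$ be a stratum of
it which is minimal among those mapping onto $Y'$. Adjunction gives a
dlt pair $(Z_1,B_1)$ with $K_{Z_1}+B_1\simq-\pi^*L'$. By (B) we have
$\lfloor B_1\rfloor\neq0$, and by minimality each component of
$\lfloor B_1\rfloor$ maps onto $W$.

Let $(Z,B_Z)$ be the pair induced on a connected component of a general
fibre of $Z_1\to g(W)$. It is projective and dlt, and
$\lfloor B_Z\rfloor\neq0$. Since $g$ is finite on $W$, the image
$\pi(\lfloor B_Z\rfloor)$ is a finite subset of $W$. The variety
$P=\pi(Z)$ has dimension $\dim Y-\dim W>0$, and we may choose $Z$ so
that $P$ is the transform of $Y_y$.

\smallskip

\emph{Step 3: conclusion.} By \eqref{deg}, Lemma \ref{cone} below
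applies with $A=L'|_P$. So a dense subset of $P$ is covered by curves of
$L'$-degree $1$ through a fixed point $x\in W$. By Step 1, their strict
transforms $C$ satisfy $L\cdot C=1$ and $M\cdot C=0$.

As $L$ is ample and Cartier, every limit of these curves is irreducible.
Hence $Y_y$ is covered by a proper family of irreducible curves through
$x$. Every curve in $Y_y$ is then numerically proportional to $C$
\cite[IV.3.13.3]{Kol96}, and so has $M$-degree zero.
\end{proof}

In the next lemma we run an MMP against the reduced boundary, in the
manner of \cite[Proposition 5.1]{KK10}.

\begin{lemm}\label{cone}
Let $(Z,B_Z)$ be a projective dlt pair with $S=\lfloor
B_Z\rfloor\neq0$. Let $\pi:Z\to P$ be a surjective morphism with
$\dim P>0$ and $\pi(S)$ finite. Suppose that $K_Z+B_Z\simq-\pi^*A$,
where $A$ is an ample $\QQ$-divisor which has degree at least $1$ on
every curve meeting $\pi(S)$. Then a dense subset of $P$ is covered by
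curves of $A$-degree $1$ through a fixed point of $\pi(S)$.
\end{lemm}

\begin{proof}
We may assume that $Z$ is $\QQ$-factorial. Choose a general effective
$\Gamma\simq\pi^*A$. The pair $(Z,B_Z+\Gamma-\frac12S)$ is klt, and its
log canonical class $-\frac12S$ is not pseudoeffective. So an MMP with
scaling for it ends with a Mori fibre space
\cite[Corollary 1.3.3]{BCHM}. The transform of $S$ is positive on each
ray of this MMP.

As long as the rays have $A$-degree zero, the steps are defined over $P$
and are crepant for $K_Z+B_Z$. The rays cannot all have degree zero, the
last one included. Indeed, $\pi$ would then factor through the base of
the Mori fibre space, which is dominated by $S$, and $P$ would be a
point.

Replace $Z$ by the model on which the first ray of positive $A$-degree
appears, and let $h$ be the contraction of this ray. The pair $(Z,B_Z)$
is still lc, and it is klt outside $S$. The divisor $-(K_Z+B_Z)$ is
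$h$-ample. Every curve contracted by $h$ meets $S$, and $h$ is finite on
$S$ because $\pi(S)$ is finite. In particular, the fibres of $h$ have
dimension at most one.

Suppose that $h$ is birational. Choose $N\geq0$ such that $-N$ is
$h$-ample. For small $\eta>0$ we have $\Nklt(Z,B_Z+\eta N)=S$. By (E),
there is a contracted curve $C$ meeting $S$ with
$(\pi^*A-\eta N)\cdot C\leq1$. Then $0<\pi^*A\cdot C<1$, and $\pi(C)$
contradicts the hypothesis on $A$.

So $h$ is of fibre type. Its general fibre $C\simeq\PP^1$ meets $S$ and
satisfies
$$0<\pi^*A\cdot C=2-B_Z\cdot C\leq 2-S\cdot C\leq1.$$
The curves $\pi(C)$ have the required properties.
\end{proof}

For rational points $M_1$ and $M$ of $\Pi$, we say that $M_1$
\emph{dominates} $M$ if $M_1-\varepsilon M\in\cC$ for some
$\varepsilon>0$. This is the case when $M_1$ lies in the relative
interior of a face of $\Pi$ containing $M$.

\begin{prop}\label{twice}
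Suppose that $M_1$ and $M_2$ dominate the same point $M$, and that
$M_1+M_2$ is in the interior of $\cC$. Then $W$ is the only stratum
which is both $M_1$-contracted and $M_2$-contracted.
\end{prop}

\begin{proof}
If not, there is such a stratum $Y$ which is minimal among the strata
different from $W$. Some multiple of $M_i-\varepsilon M$ has a section
which does not vanish identically on $Y$. Multiplication by the powers
of this section shows that $\psi_M|_Y$ factors rationally through
$\psi_{M_i}|_Y$. Both maps have an image of dimension $\dim W$. Hence
the variety $Y_y$ of Proposition \ref{lines} is the same for $M$, $M_1$
and $M_2$.

Let $C\subset Y_y$ be a curve meeting $W$. By Proposition \ref{lines},
$(M_1+M_2)\cdot C=0$. But $M_1+M_2-\varepsilon L$ is $W$-free for small
$\varepsilon>0$, so it has nonnegative degree on $C$. This is a
contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{lef}}

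To use Lemma \ref{facet}, we need perturbations of $B$ on which many of
the forms $\ell_\Sigma$ are negative. They come from the following
lemma.

\begin{lemm}\label{eff}
Let $M$ be a rational point of $\Pi$. There is a subspace $V'\subset V$
of codimension at most $\beta(d)$ such that, for every $D\in V'$, the
divisor $a(M+\Delta)+D$ is $\QQ$-effective for $a\gg0$.
\end{lemm}

\begin{proof}
The generic fibre of $f$ has dimension at most $d$. By (F), $|mL|$ is
base point free over a dense open subset $T^\circ\subset T$. Let
$m\Gamma$ be a general member of $|mL|$. Then $(X,\Delta+\Gamma)$ is klt
over $T^\circ$, and $K_X+\Delta+\Gamma\simq0$.

On a small $\QQ$-factorialization of $X$, run an MMP over $T$ for the
$\QQ$-effective divisor $P=M+\Delta$. Let $X_1$ be the result, and
denote transforms on $X_1$ by the index $1$. There is a contraction
$h:X_1\to T_1$ over $T$ such that $P_1$ is $\QQ$-linearly equivalent to
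the pull-back of an ample divisor. Let $\Phi$ be the geometric generic
fibre of $h$. It has dimension at most $d$, and its field of definition
is abstractly isomorphic to $\CC$.

Since $M_1$ is $\QQ$-effective and $(M_1+\Delta_1)|_\Phi\simq0$, we have
$\Delta_1|_\Phi=0$. The MMP is crepant for $K_X+\Delta+\Gamma$. So
$(\Phi,\Gamma_1|_\Phi)$ is klt and $K_\Phi+\Gamma_1|_\Phi\simq0$.
Moreover $\Gamma_1|_\Phi$ is big and $m\Gamma_1|_\Phi$ is integral.
Therefore $\rho(\Phi)\leq\beta(d)$.

Let $V'$ consist of the $D\in V$ with $D_1|_\Phi\equiv0$. Since $\Phi$
is of Fano type, such a $D_1$ is $\QQ$-linearly equivalent to a divisor
which is vertical over $T_1$. Hence $aP_1+D_1$ is $\QQ$-effective for
$a\gg0$. The divisors contracted by the MMP lie in the support of every
effective divisor $\QQ$-linearly equivalent to $P$. So, after increasing
$a$, the divisor $aP+D$ is $\QQ$-effective too.
\end{proof}

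We now prove \eqref{goal}.

\smallskip

\emph{Step 1: a flag of faces.} Since $\Pi$ contains no line, it has a
flag of faces
$$\Pi=\Pi_0\supset\Pi_1\supset\cdots\supset\Pi_k,$$
with $\Pi_j$ of codimension $j$. For $1\leq j\leq k$, choose a facet
$\Sigma_j$ of $\Pi$ which contains $\Pi_j$ but not $\Pi_{j-1}$, and
write $\ell_j=\ell_{\Sigma_j}$. Choose rational points $M_j$ and $R_j$
in the relative interiors of $\Pi_j$ and $\Sigma_j$. They all dominate
the vertex $M_k$, and
\begin{equation}\label{tri}
\ell_j(R_j)=0,\qquad \ell_j(M_i)=0\ \text{ for } i\geq j,\qquad
\ell_j(M_{j-1})>0.
\end{equation}
In particular, $M_{j-1}+R_j$ is in the interior of $\cC$.

Evaluating on the vectors $M_{j-1}-M_k\in V$, we see from \eqref{tri}
that $\ell_1,\dots,\ell_k$ restrict to a basis of the dual of $V$. Let
$V'$ be given by Lemma \ref{eff} for $M=M_k$. Choose
$J\subset\{1,\dots,k\}$ such that the $\ell_j$ with $j\in J$ restrict to
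a basis of the dual of $V'$. Then $|J|\geq k-\beta(d)$, so it is enough
to show that $|J|\leq d$. There are $D\in V'$, a number $a>0$ and a
divisor $N\geq0$ such that
$$\ell_j(D)=-1\ \text{ for all } j\in J,\qquad
N\simq a(M_k+\Delta)+D.$$

\smallskip

\emph{Step 2: perturbations of $B$.} To each
$M\in\{M_0,\dots,M_k,R_1,\dots,R_k\}$ we attach an effective Cartier
divisor $H_M$. If $X$ is $M$-contracted, we put $H_M=0$. Otherwise,
$H_M$ is the divisor of a general section vanishing on $W$ of a large
multiple of $M$. In this case, a centre lies in $H_M$ if and only if it
is $M$-contracted.

Fix a log resolution of $B$, $\Delta$, $N$ and all the $H_M$, with its
set $\cE$ as in (C). Put
$$\Theta_*=\Delta-B+\delta(N-a\Delta)\simq\delta(aM_k+D).$$
We take $0<\delta<1/a$ so small that $\ord_E\Theta_*<0$ for all
$E\in\cE$. Call a divisor $\Theta$ \emph{admissible} if
$\Theta-\Theta_*$ is a nonnegative combination of the $H_M$ and
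$\ord_E\Theta\leq0$ for all $E\in\cE$.

For admissible $\Theta$ and small $\varepsilon>0$, the divisor
$B+\varepsilon\Theta$ is effective and $(X,B+\varepsilon\Theta)$ is lc.
Its strata are strata of $(X,B)$, so they all contain $W$. By (B), there
is a smallest one, which we denote by $Y(\Theta)$.

We claim that, for $\Theta$ admissible and $M$ as above, there is
$\lambda\geq0$ such that $\Theta[M]:=\Theta+\lambda H_M$ is admissible
and
\begin{equation}\label{cut}
Y(\Theta[M])\ \text{ is $M$-contracted and contained in }\ Y(\Theta).
\end{equation}
This is clear if $X$ is $M$-contracted. Otherwise, take the largest
$\lambda$ for which $\Theta+\lambda H_M$ is admissible. It exists
because $W\subset H_M$. Some $E\in\cE$ then has $\ord_EH_M>0$ and
$\ord_E\Theta[M]=0$. Its image is an $M$-contracted centre containing
$Y(\Theta[M])$. Finally, since $\Theta[M]\geq\Theta$, every stratum of
$(X,B+\varepsilon\Theta)$ is a stratum of $(X,B+\varepsilon\Theta[M])$.
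This proves the claim.

\smallskip

\emph{Step 3: a chain of strata.} Put $\Theta_{k+1}=\Theta_*$, and
define successively
$$\Theta_j=\Theta_{j+1}[M_j],\qquad Y_j=Y(\Theta_j),\qquad
j=k,k-1,\dots,0.$$
By \eqref{cut}, $Y_j$ is $M_j$-contracted and
$$Y_0\subset Y_1\subset\cdots\subset Y_k\subset F.$$

Let $j\in J$ and put $\Theta'=\Theta_j[R_j]$. Then
$K_X+B+\varepsilon\Theta'+L\simq\varepsilon Q$, where $Q\in\Lambda$ is
the sum of $\delta D$ and a combination of $R_j,M_j,\dots,M_k$. By
\eqref{tri}, $\ell_j(Q)=-\delta<0$. Lemma \ref{facet} therefore shows
that $Y(\Theta')\neq W$.

By \eqref{cut}, $Y(\Theta')$ is $R_j$-contracted and lies in $Y_j$. By
Proposition \ref{twice} it is not $M_{j-1}$-contracted, so it does not
lie in $Y_{j-1}$. Hence $\dim Y_{j-1}<\dim Y_j$ for every $j\in J$. It
follows that $|J|\leq\dim F\leq d$. This proves \eqref{goal} and Theorem
\ref{lef}.\qed

\section{Proof of Theorem \ref{main}}

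The first assertion is the case $\Delta=0$, $L=-K_X$ of the second. By
Stein factorization, we may assume that $f_*\OO_X=\OO_T$, that $T$ is
affine and that $F=f^{-1}(t)$. The divisor $-(K_X+\Delta+L)$ is
semiample by the base point free theorem. Adding to $\Delta$ a general
effective divisor in its $\QQ$-linear equivalence class, we may assume
that $K_X+\Delta+L\simq0$.

\medskip

\noindent$\bullet$ First case: $T$ is a point. We show, by induction on
$e=\dim X\leq d$, that
\begin{equation}\label{abs}
b_2(X)=\rho(X)\leq e\,(d+\beta(d)).
\end{equation}
This is clear for $e=0$, so let $e\geq1$. Let $m\Gamma$ be a general
member of $|mL|$. On a small $\QQ$-factorialization of $X$, run an MMP
for $-(K_X+\Gamma)\simq\Delta$. The resulting pair $(X_1,\Gamma_1)$ is
klt, because the MMP is crepant for the klt pair $(X,\Delta+\Gamma)$.
Moreover $X_1$ is of Fano type and $-(K_{X_1}+\Gamma_1)$ is nef. By (F),
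there is $B_1\geq0$ such that $(X_1,\Gamma_1+B_1)$ is lc and
$r(K_{X_1}+\Gamma_1+B_1)\sim0$.

On a common resolution, the pull-back of $K_{X_1}+\Gamma_1$ exceeds that
of $K_X+\Gamma$, taken from the $\QQ$-factorialization, by an effective
divisor. Hence the crepant transform of $\Gamma_1+B_1$ on $X$ has the
form $\Gamma+B$ with $B\geq0$. The pair $(X,B)$ is lc, $rB$ is integral
and $K_X+B+L\simq0$.

If $(X,B)$ is klt, choose a new general member $m\Gamma'$ of $|mL|$.
Then $(X,B+\Gamma')$ belongs to the bounded family of (F), and
$\rho(X)\leq\beta(d)$.

If $(X,B)$ is not klt, Theorem \ref{lef} gives
$\rho(X)\leq\rho(W)+d+\beta(d)$ for its minimal centre $W$. By (D),
there is a klt pair $(W,\Delta_W)$ with $K_W+\Delta_W+L|_W\simq0$. Since
$\dim W<e$, the induction hypothesis applies to $W$, and \eqref{abs}
follows.

\medskip

\noindent$\bullet$ Second case: $\dim T>0$. Let $\lambda$ be the log
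canonical threshold of the ideal $\mathfrak m_t\OO_X$ with respect to
$(X,\Delta)$. Choose an integer $s>\lambda$, and let $H_1,\dots,H_s$ be
the divisors on $X$ of general linear combinations of generators of
$\mathfrak m_t$. Put
$$B=\Delta+\frac{\lambda}{s}(H_1+\cdots+H_s).$$
Then $K_X+B+L\simq0$. The pair $(X,B)$ is lc and not klt, and it is klt
outside $F$. By (D), the inequality \eqref{abs} applies to its minimal
centre $W\subset F$. Theorem \ref{lef} now gives
$$b_2(F)\leq\rho(W)+d+\beta(d)\leq(d+1)(d+\beta(d))=:c(d).\qed$$

\begin{proof}[Proof of Corollary \ref{blow}]
Let $E_1,\dots,E_s$ be the exceptional prime divisors which meet the
fibre $F$. It is enough to show that their classes in $H^2(F,\QQ)$ are
independent. Suppose that $\sum a_iE_i$ has class zero. By the
exponential sequence, a multiple of it is the divisor of a meromorphic
function on an analytic neighbourhood of $F$. On $T$, this function has
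no zeros or poles in codimension one. It is therefore a unit, and all
the $a_i$ vanish.
\end{proof}

\begin{proof}[Proof of Corollary \ref{fano}]
Let $f:X\to T$ be the morphism, and put $n=\dim X$ and $c=c(d)$. If
$\dim T\leq2d(c+2)+2$, then $n$ is bounded in terms of $d$, and
$\rho(X)\leq c(n)$. Suppose from now on that $\dim T>2d(c+2)+2$. By the
Lefschetz theorem, $\rho(T)=1$, and the class of a subvariety of $T$ of
codimension at most $2d$ is a positive multiple of a power of the
hyperplane class. So any $c+1$ such subvarieties have a common point.

Assume that $\rho(X)>c+1$. Then $\NE(X/T)$ has $c+1$ linearly
independent extremal rays. Their contractions have fibres of dimension
at most $d$. By the Ionescu--Wi\'sniewski inequality
\cite[Theorem 1.1]{Wis91}, the dimensions of the locus of a ray and of a
nontrivial fibre add up to at least $n$. So the locus of each ray has
dimension at least $n-d$, and its image in $T$ has codimension at most
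$2d$. These $c+1$ images have a common point. The fibre over this point
contains a curve of each ray, so its second Betti number is at least
$c+1$. This contradicts Theorem \ref{main}. Hence $\rho(X)\leq c+1$.
\end{proof}

\end{document}
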